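\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Sn}{\mathfrak S}
\newcommand{\An}{\mathfrak A}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Symmetric and alternating covers]{The irreducible components of the space of symmetric and alternating covers of algebraic curves of polylogarithmic genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

The first aim of this paper is to determine the irreducible components of the space of degree $n$ covers $C\to C'$ with monodromy group $\Sn_n$ or $\An_n$ and with arbitrarily prescribed ramification. We prove the following (Theorem \ref{main}).

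\smallskip
{\em If $n$ is large and $C'$ has genus $g\geq(\log n)^{100}$, this space has one or two components. It has two exactly when all the local monodromy classes split in the double cover of the group, and they are then distinguished by a sign.}
\smallskip

Nothing is assumed about the branch points, and there may be none. The hypothesis on $g$ is optimal up to the exponent: for infinitely many $n$ the statement fails for $\An_n$ in some genus $g\geq(\log n)/18$ (Proposition \ref{sharp}).

For a cyclic group the numerical type of a cover determines its component in every genus. This goes back to Nielsen \cite{Ni}, and is the first main theorem of Catanese's paper \cite{Ca}, which points to the problem for other groups. Abelian groups were treated by Edmonds \cite{Ed}, and dihedral groups by Catanese, L\"onne and Perroni \cite{CLP1}.

For an arbitrary finite group $G$, Dunfield and Thurston \cite{DT} in the unramified case, building on Livingston \cite{Li}, and Catanese, L\"onne and Perroni \cite{CLP2} in general, showed that a homological invariant separates the components when $g\gg0$. Their proofs split off a handle with trivial monodromy once $g>|G|$, which for $\Sn_n$ means $g>n!$, and the final threshold is not effective. Funar and Lochak \cite{FL} showed that no threshold works for all finite simple groups at once.

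For $\Sn_n$ there is also the line of work descending from Clebsch and Hurwitz (see \cite{GK}, \cite{GHS}, \cite{Kan}, \cite{KK}), which depends on having simple branch points. The sign in our theorem is the lifting invariant of Fried and Serre (\cite{Fr}, \cite{Se}).

Our second aim, and the main step towards the first, is an equidistribution theorem (Theorem \ref{equi}): in genus at least $(\log n)^{99}$, the monodromy of {\em any} such cover along a random simple loop is almost uniform in the group. In this range the generators of the surface group are far too few for a counting argument, since their subproducts take only $2^{2g}$ values, a tiny fraction of $n!$. The proof instead follows the entropy of the monodromy, and uses approximate groups.

The paper is organized as follows.

In the first section we show that a random simple loop equidistributes tuples of polylogarithmic length. The tool is that of random subproducts, familiar from computational group theory \cite{BLS}.

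In the second section we prove that an approximate subgroup of $\Sn_n$ cannot be approximately sharply $m$-transitive for large $m\leq n/2$. The idea of letting a setwise stabilizer act by conjugation on a pointwise stabilizer is taken from Helfgott and Seress \cite{HS}.

In the third section we prove a dichotomy: given the images of $j$ random points under a random simple loop, the image of one more point is either almost determined or almost uniform. This is a sharp threshold forced by symmetry, in the spirit of Bourgain and Kalai \cite{BK} and of the work on Reed--Muller codes \cite{KKM}.

The fourth section plays these two results against each other to obtain equidistribution. In the fifth we show that trivial handles can be cancelled, by a quantitative form of homological stability for symmetric groups in degree two. The sixth contains the classification, and the last one some questions.

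\section{Vectors and simple loops}

Permutations act on the right. We write $[x,y]=xyx^{-1}y^{-1}$, ${}^zx=zxz^{-1}$, $[n]=\{1,\dots,n\}$ and $(n)_m=n!/(n-m)!$. Tuples of points have distinct entries. Throughout, $n$ is larger than an absolute constant, $L:=\log n$, and implied constants are absolute.

Let $\Pi_h$ be the free group on $\alpha_1,\beta_1,\dots,\alpha_h,\beta_h$, the fundamental group of a surface of genus $h$ with one boundary circle. The mapping class group $\Map_h$ of this surface is the group of automorphisms of $\Pi_h$ which fix $\prod[\alpha_i,\beta_i]$ (see \cite{FM}).

\begin{defin}
A {\bf vector} of genus $h$ over a group $G$ is a homomorphism $\Pi_h\to G$. We write it as a word $v=\{a_1,b_1\}\cdots\{a_h,b_h\}$ in {\bf handles}, and set $\ev(v):=\prod[a_i,b_i]$. We write $v\sim v'$ for vectors in the same $\Map_h$-orbit. The {\bf group} of an orbit is the common image of its vectors.

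A {\bf block} is a set of consecutive handles. Its mapping class group is a subgroup of $\Map_h$. A {\bf simple loop} is an element of the $\Map_h$-orbit of $\alpha_1$; it is represented by a nonseparating simple closed curve.
\end{defin}

The following substitutions are automorphisms which preserve the product of commutators:
\begin{gather}
\{a,b\}\sim\{a,ba\},\qquad \{a,b\}\sim\{aba^{-1},a^{-1}\},\label{m1}\\
vw\sim({}^{\ev(v)}w)\,v\sim w\,({}^{\ev(w)^{-1}}v),\label{m2}\\
\{a,b\}\{a',b'\}\sim({}^a\{c,b'\})\,\{a,b'b\},\qquad c:=ba^{-1}b^{-1}a'.\label{m3}
\end{gather}

\begin{lemma}\label{loops}
i) The $\alpha_i$ and $\beta_i^{-1}$ are simple loops. If $u,u'$ are simple loops of disjoint blocks $B<B'$, then $uu'$ is a simple loop, and $(u,u')$ is in the orbit of $(\alpha_1,\alpha_h)$.

ii) Let $G$ be finite and let $v$ be uniformly distributed in an orbit. Then the values of all simple loops have the same law. So do the values of all pairs $(u,u')$ as in i), and so do all blocks of a given length. Disjoint blocks, conditioned on their own orbits and on the remaining handles, are independent and uniform in these orbits.
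\end{lemma}

\begin{proof}
By \eqref{m2} any block can be moved to the left or to the right without being changed. With \eqref{m1} this gives the first assertion. Acting inside $B$ and $B'$ we may take $(u,u')=(\alpha_i,\alpha_j)$, and move these handles to the two ends. We may also take $(u,u')=(\beta_i^{-1},\beta_j^{-1})$, make the handles adjacent, and apply \eqref{m3}. Part ii) follows from the invariance of the uniform measure.
\end{proof}

For $I\subset[h]$ let $a_I$ be the product of the $a_i$, $i\in I$, in increasing order. If $I\neq\emptyset$ it is the value of a simple loop. The same holds for the subproducts of the $b_i^{-1}$.

\begin{lemma}\label{gen}
Let $v$ be uniform in an orbit whose group $\Gamma$ is finite and acts on a finite set $X$. A block of $k$ handles has the same orbits on $X$ as $\Gamma$, except with probability at most $|X|(7/8)^k$.
\end{lemma}

\begin{proof}
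If $u_1,\dots,u_s$ do not all lie in a subgroup $M$, at least half of their subproducts lie outside $M$. Indeed, two subproducts which differ only in the presence of the first $u_i\notin M$ cannot both lie in $M$.

Let $N_i$ be the number of orbits of the first $i$ handles, minus the number of orbits of $\Gamma$. Condition on these handles. At least $N_i$ of their orbits $Y$ are not $\Gamma$-invariant. For such a $Y$, either half of the subproducts of the remaining $a_j$, or half of those of the remaining $b_j^{-1}$, do not preserve $Y$. All nonempty subproducts have the conditional law of $a_{i+1}$. So $Ya_{i+1}\neq Y$ with probability at least $1/4$.

If $s$ orbits are not preserved, the number of orbits drops by at least $s/2$. Hence $\EE N_{i+1}\leq\frac78\EE N_i$.
\end{proof}

\begin{lemma}\label{mix}
Assume moreover that $\Gamma$ is transitive on $X$ and that the genus is at least $2k$. Let $T:=\prod_{i=1}^k\frac{1+a_i}2$, acting on $\ell^2(X)$, and let $P$ be the projection onto the constants. Then $\EE\|T-P\|^2=O(|X|^3(7/8)^k)$.
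\end{lemma}

\begin{proof}
Let $f$ be a unit vector orthogonal to the constants, and put
$$f_i:=f\prod_{j\leq i}\frac{1+a_j}2,\qquad N_i:=\EE\|f_i\|^2,\qquad D_i:=\EE\|f_ia_{i+1}-f_i\|^2 .$$
The parallelogram law gives $D_i=4(N_i-N_{i+1})$. In the definition of $D_i$ we may replace $a_{i+1}$ by any simple loop in the handles after the $i$-th.

Now $f_k$ is the mean of the vectors $f_ia_I$, $I\subset(i,k]$. So $\|f_i\|^2-\|f_k\|^2$ is their variance, which is at most the mean of $\|f_ia_I-f_i\|^2$. Thus $N_i-N_k\leq D_i$, that is, $N_{i+1}-N_k\leq\frac34(N_i-N_k)$. It follows that $D_{k-1}\leq4(3/4)^{k-1}$.

If the handles $k,\dots,2k-1$ are transitive on $X$, then joining points by paths gives $\|f_{k-1}\|^2\leq|X|^2\sum_u\|f_{k-1}u-f_{k-1}\|^2$, where $u$ runs over their $2k$ entries. By Lemma \ref{gen}, $N_k\leq N_{k-1}\leq2k|X|^2D_{k-1}+|X|(7/8)^k$. Now sum over an orthonormal basis.
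\end{proof}

From now on $k:=\lceil L^{26}\rceil$. An orbit over $\Sn_n$ is called {\bf full} if its group contains $\An_n$.

\begin{cor}\label{basic}
Let $v$ be uniform in a full orbit of genus $h$, with group $G$. Let $X$ be either $G/\An_n$ or the set of $s$-tuples, where $s\leq10L^{24}$.
\begin{itemize}
\item[a)] A block of at least $k$ handles generates $G$, except with probability $n^{-100}$.
\item[b)] If $h\geq2k$, the operator $T$ formed from a block of $k$ handles satisfies $\|T-P\|\leq1/2$, except with probability $n^{-100}$.
\item[c)] If $h\geq2k$ and $\tau,\tau'\in X$, then $\big||X|\Pr(\tau a_1=\tau')-1\big|\leq n^{-100}$.
\end{itemize}
\end{cor}

\begin{proof}
A $6$-transitive group contains $\An_n$, by the classification of finite simple groups (see \cite{Cam}). So a) follows from Lemma \ref{gen}, applied to $6$-tuples and to $G/\An_n$. Parts b) and c) follow from Lemma \ref{mix}, since $\log|X|\leq10L^{25}$ and $\EE T=(1-2^{-k})\EE a_1+2^{-k}$.
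\end{proof}

\section{Sharply transitive approximate groups}

A finite symmetric subset $H\ni1$ of a group is a {\bf $K$-approximate subgroup} if $H^2$ is covered by $K$ translates of $H$. Then $|H^j|\leq K^{j-1}|H|$. We shall use the noncommutative Balog--Szemer\'edi--Gowers theorem in the following form.

\begin{theo}[Tao, {\cite[Theorem 5.4]{Ta}}]\label{bsg}
Let $K\geq2$, and let $A,B,C$ be subsets of a group with at most $KM$ elements each. Assume that $ab\in C$ for at least $M^2/K$ pairs $(a,b)\in A\times B$. Then there are a $K^{O(1)}$-approximate subgroup $H$ and an element $z$ such that $|H|\leq K^{O(1)}M$ and $|A\cap zH|\geq K^{-O(1)}M$.
\end{theo}

By a theorem of Jordan, a sharply $m$-transitive group of degree $n\geq m+3$ has $m\leq5$. Here is an approximate version. We denote Shannon entropy by $\HH$.

\begin{prop}\label{jordan}
Let $m\leq n/2$ and $1\leq\log K\leq m/L^5$. There is no $K$-approximate subgroup $H\subset\Sn_n$ such that $|H|\leq K(n)_m$ and $|EH|\geq(n)_m/K$ for some $m$-tuple $E$.
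\end{prop}

\begin{proof}
Suppose that $H$ exists. Put $\kappa:=\log K$ and $q:=\lceil m/L^3\rceil$. Let $H^j_R$ be the set of elements of $H^j$ which fix $R$ pointwise. If $R$ arises from a tuple $\tau\in EH$ by deleting $s$ entries, then
\begin{equation}\label{stab}
|H^j_R|\leq n^sK^{O(1)}\qquad(j\leq6).
\end{equation}
Indeed, $|H^j_E|\,|EH|\leq|H^{j+1}|\leq K^{j+2}|EH|$ for all $j$. Conjugation passes from $E$ to $\tau$ and raises $j$ by $2$. Finally, $H^j_R$ meets at most $n^s$ cosets of the stabilizer of $\tau$, each in at most $|H^{2j}_\tau|$ elements.

\smallskip
{\bf Step 1: a stabilizer which mixes most points.}
Take $\tau\in EH$ and $y\in H$, uniform and independent. By \eqref{stab} we have $\HH(\tau y\mid\tau)\geq\log|H|-O(\kappa)$. So $(\tau,\tau y)$ has relative entropy $O(\kappa)$ with respect to the uniform law on pairs of $m$-tuples.

Apply the chain rule to the successive pairs $(\tau_i,\tau_iy)$. We find an index $i$ with $m-q\leq i<m$, and values $R$ of $(\tau_1,\dots,\tau_i)$ and $R'$ of $Ry$, conditionally on which $(\tau_{i+1},\tau_{i+1}y)$ has relative entropy $O(\kappa/q)=O(L^{-2})$. Under this conditioning $p:=\tau_{i+1}$ and $y$ are still independent.

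Fix $y_0\in H$ with $Ry_0=R'$. Put $u:=yy_0^{-1}\in H^2_R$ and $\Omega:=[n]\setminus R$. By Pinsker's inequality, $(p,pu)$ is within $O(1/L)$ of the uniform law on $\Omega^2$, in total variation. Let $\Omega_0$ be the set of $p\in\Omega$ for which $pu$ is within $1/10$ of the uniform law on $\Omega$. Then $|\Omega\setminus\Omega_0|=O(|\Omega|/L)$.

Let $u_1,u_2,\dots$ be independent copies of $u$, and let $N_j$ be the number of orbits of $\langle u_1,\dots,u_j\rangle$ which meet $\Omega_0$. All of these but one have at most $|\Omega|/2$ points, and each of those is joined to another one by $u_{j+1}$ with probability at least $1/3$. So $\EE(N_{j+1}-1)\leq\frac56\EE(N_j-1)$. We can therefore fix $u_1,\dots,u_s\in H^2_R$, with $s=O(L)$, such that $\Omega_0$ lies in one orbit.

\smallskip
{\bf Step 2: its centralizer is large.}
Fix $p_0\in\Omega_0$. Let $M$ be the group of permutations which preserve the set $R$, commute with all the $u_j$, and fix $p_0$. It fixes $\Omega_0$ pointwise.

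The coset $My$ is determined by the set $Ry$, the elements $y^{-1}u_jy$, and the point $p_0y$. Let $y$ vary in $H$ with the set $Ry$ fixed. Then each $y^{-1}u_jy$ lies in a conjugate of $H^6_R$ which depends only on this set. By \eqref{stab}, $H$ meets at most $\binom ni(n^qK^{O(1)})^sn$ cosets of $M$. Since $|H|\geq\binom ni\,i!/K$, we get
$$\log|H^2\cap M|\geq\log i!-O(qL^2+\kappa L)\geq m\log m-2m .$$

\smallskip
{\bf Step 3: its centralizer is small.}
The complement of $\Omega_0$ has density $\theta\leq m/n+O(1/L)$ in $[n]$. By Hoeffding's inequality, the proportion of $m$-tuples with more than $(\theta+1/L)m$ entries outside $\Omega_0$ is at most $\exp(-2m/L^2)<1/K$. So some tuple in $EH$ has at most this many, and \eqref{stab} gives
$$\log|H^2\cap M|\leq m^2L/n+O(m).$$
Hence $\log m\leq mL/n+O(1)$. If $m\leq n/L$, this contradicts $m\geq L^5$. If $n/L<m\leq n/2$, it gives $L-\log L\leq L/2+O(1)$, which is false.
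\end{proof}

\section{A dichotomy for the entropy of a simple loop}

\begin{defin}
Let $a$ be a random permutation and $Z$ another random variable. Independently of these, choose uniformly a $j$-subset $F\subset[n]$ and a point $p\notin F$. Set
$$\psi(j;a|Z):=\HH(pa\mid F,p,a|_F,Z).$$
If $v$ is uniform in an orbit $O$, let $\psi_O(j)$ be this quantity for $a=a_1$ and trivial $Z$. Let $\mu(h,j)$ be the infimum of $\psi_O(j)$ over all full orbits of genus at least $h$.
\end{defin}

These quantities are nonincreasing in $j$, and are at most $\log(n-j)$.

In an orbit of genus $h'$ we shall write $x:=a_1$ and $y:=a_{h'}$. By Lemma \ref{loops}, $x$, $y$ and $xy$ have the same law. Suppose that the orbit is full and $h'>h\geq k$. Condition on the first handle and on the orbit of the remaining block, or on the last handle and the orbit of the remaining block. Corollary \ref{basic} a) gives
\begin{equation}\label{cond}
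\psi(j;y|x),\ \psi(j;x|y)\ \geq\ (1-n^{-100})\,\mu(h,j).
\end{equation}

We recall three standard facts. For probability vectors $\nu,\nu'$, the Hellinger distance $\|\sqrt\nu-\sqrt{\nu'}\|$ is at least the total variation distance, and its square is at most the relative entropy. Next let $\nu$ be a law on $N$ points, and put $\varphi(s):=s\log N-s\log s-(1-s)\log(1-s)$. Then
\begin{equation}\label{fano}
\HH(\nu)\leq\varphi(s)\qquad\text{and}\qquad\HH(\nu)\geq\log N-\varphi(s'),
\end{equation}
where $s$ is the probability that two independent samples differ, and $s'$ is the total variation distance from the uniform law. These are the inequalities of Fano and of Fannes--Audenaert. By concavity they also hold for averages.

Put $\eta:=L^{-16}$ and $\delta:=L^{-24}$.

\begin{prop}\label{dich}
Let $h\geq2k$, $0<d\leq j\leq n-2$ and $d\geq\delta\min(j,n-j)$. If $\beta:=\mu(h,j)\geq n^{-5}$, then
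$$\mu(h+1,j-d)\geq\min\{(1+\eta)\beta,\ \log(n-j)-L^{-6}\}.$$
\end{prop}

\begin{proof}
Let $O$ be a full orbit of genus at least $h+1$ with $\psi_O(j-d)\leq(1+\eta)\beta$. It suffices to prove that $\psi_O(j)\geq\log(n-j)-L^{-6}$.

Let $\mathcal H$ be the Hilbert space of real functions of $(F,p,q)$, where $|F|=j$, $p\notin F$ and $q\in[n]$. The squared norm is obtained by averaging over $(F,p)$ and summing over $q$. The group $\Sn_n$ acts unitarily by $(z\Phi)(F,p,q):=\Phi(Fz,pz,qz)$.

Let $a'$ have the law of a simple loop in $O$. To a permutation $a$ in the support of this law we attach the unit vector
$$\Phi(a)(F,p,q):=\Pr\big(pa'=qa\ \big|\ a'|_F=a|_F\big)^{1/2}.$$
For a random $a$, define $\Phi(a|Z)$ in the same way, taking for $a'$ the conditional law of $a$ given $Z$. For random vectors, $U\doteq V$ will mean $\EE\|U-V\|^2=O(\eta\beta)$.

\smallskip
{\bf Step 1: $\Phi(y)$ is almost invariant under simple loops.}
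The bound of the Hellinger distance by relative entropy gives, for a simple loop $a$,
$$\EE\|\Phi(a|Z)-\Phi(a)\|^2\leq\psi_O(j)-\psi(j;a|Z).$$
We have $\psi(j;xy|y)=\psi(j;x|y)$ and $\psi(j;xy|x)=\psi(j;y|x)$. By \eqref{cond}, the right hand side is at most $2\eta\beta$ in all four cases. Directly from the definition, $\Phi(xy|y)=\Phi(x|y)$ and $\Phi(xy|x)=x\Phi(y|x)$. Therefore
$$\Phi(x)\doteq\Phi(xy)\doteq x\Phi(y).$$

Let $u=a_I$ with $\emptyset\neq I\subset[2,k+1]$. Each of the pairs $(x,u)$ and $(u,y)$ has the law of $(x,y)$. From $x\Phi(u)\doteq\Phi(x)\doteq x\Phi(y)$ we get $\Phi(u)\doteq\Phi(y)$, and so also $\Phi(x)\doteq\Phi(y)$. Since $\Phi(u)\doteq u\Phi(y)$, we conclude that
\begin{equation}\label{inv}
a_I\Phi(y)\doteq\Phi(y)\qquad\text{for all }I\subset[2,k+1].
\end{equation}

\smallskip
{\bf Step 2: $\Phi(y)$ has low degree.}
Let $F^-\subset F$ be a random subset of size $j-d$, and define $\Phi^-$ like $\Phi$, with $F^-$ in place of $F$. As before,
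$$\EE\sum_q\big(\Phi(y)(F,p,q)-\Phi^-(y)(F^-,p,q)\big)^2\leq\psi_O(j-d)-\psi_O(j)\leq\eta\beta.$$

Fix $y,p,q$ and put $N:=n-1$. The functions on the $j$-subsets of an $N$-set decompose into orthogonal levels $V_i$. The level $V_i$ is spanned by the translates of $\prod_{e=1}^i(1_{2e-1\in F}-1_{2e\in F})$, and $V_0\oplus\dots\oplus V_t$ is spanned by the functions $1_{S\subset F}$ with $|S|\leq t$ (see \cite{Fi}).

Take the conditional expectation of one of these products, first given $F^-$ and then given $F$. This multiplies it by
$$\theta_i=\frac{(j-d)_i}{(j)_i}\cdot\frac{(N-j)_i}{(N-j+d)_i}\leq(1+\delta)^{-i}.$$
So a function $f=\sum f_i$ has squared distance at least $\sum(1-\theta_i)\|f_i\|^2$ from every function of $F^-$.

Put $t:=\lceil1/\delta\rceil$, so that $\theta_i\leq1/2$ for $i>t$. Let $\mathcal H_t\subset\mathcal H$ be spanned by the functions $1_{p=p_0}1_{q=q_0}1_{S\subset F}$ with $|S|\leq t$. We have shown that the projection $\Phi_t$ of $\Phi(y)$ to $\mathcal H_t$ satisfies $\Phi_t\doteq\Phi(y)$.

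\smallskip
{\bf Step 3: $\Phi(y)$ is almost invariant under $\Sn_n$.}
Let $\Pi$ be the projection onto the invariants of $\mathcal H$. The subspace $\mathcal H_t$ is invariant, and its irreducible constituents occur in the permutation module on $(t+2)$-tuples. Let $T$ be the mean of the $a_I$ in \eqref{inv}.

By Corollary \ref{basic} b), except with probability $n^{-100}\leq\eta\beta$, the operator $T$ has norm at most $1/2$ on the nontrivial constituents of $\mathcal H_t$. In that case
$$\|\Phi_t-\Pi\Phi_t\|\leq2\|\Phi_t-T\Phi_t\|\leq2\|\Phi(y)-T\Phi(y)\|.$$
By \eqref{inv} and Step 2 we obtain $\Phi(y)\doteq\Pi\Phi(y)\doteq\Pi\Phi(x)$.

The function $\Pi\Phi(x)$ vanishes for $q\in F$. It takes a value $\lambda_0$ for $q=p$ and a value $\lambda_1$ elsewhere. Both values lie in $[0,1]$ and depend only on $x$.

\smallskip
{\bf Step 4: $\lambda_0$ is close to $\lambda_1$.}
Put $\rho(q):=\Pr(pa'=q\mid a'|_F=y|_F)^{1/2}$. Step 3 says that
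\begin{equation}\label{model}
\EE\big\|\rho-\lambda_1 1_{[n]\setminus Fy}-(\lambda_0-\lambda_1)1_{\{py\}}\big\|^2=O(\eta\beta),
\end{equation}
the norm being that of $\ell^2([n])$.

Let $\mathcal G$ consist of the first handle and the orbit of the remaining block. Let $y'$ be a conditionally independent copy of $y$, given $(\mathcal G,F,p,y|_F)$. Then \eqref{model} also holds for $y'$, with the same $\rho,\lambda_0,\lambda_1$. Subtracting,
$$\EE\big[(\lambda_0-\lambda_1)^2\,1_{py\neq py'}\big]=O(\eta\beta).$$

For every value of $\mathcal G$ whose remaining orbit is full, the conditional entropy of $py$ is at least $\beta\geq n^{-5}$. By \eqref{fano} we then have $\Pr(py\neq py'\mid\mathcal G)\geq\beta/(8L)$. The other values of $\mathcal G$ have total probability at most $n^{-100}$. Hence $\EE(\lambda_0-\lambda_1)^2=O(\eta L)$.

By \eqref{model}, the unit vector $\rho$ is thus within $O(\eta L)$, in mean square, of a nonnegative constant on $[n]\setminus Fy$. So the law $\rho^2$ is on average within $O(\sqrt{\eta L})$ of the uniform law in total variation. The second inequality in \eqref{fano} gives $\psi_O(j)\geq\log(n-j)-O(L^{-13/2})$.
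\end{proof}

\section{Equidistribution of simple loops}

Proposition \ref{dich} turns a very weak bound at $j$ into an almost optimal one slightly below $j$. We now use Proposition \ref{jordan} to recover the weak bound at a point well above $j$.

Put $J:=\lceil7L^{17}\rceil$ and $\ell_0:=\lceil L^{24}\rceil$.

\begin{prop}\label{grow}
Let $h\geq2k$ and $\ell:=\min(m,n-m)\geq\ell_0$, and assume that $\mu(h,m)\geq n^{-5}$. Put $m_0:=m-\ell$, $n':=n-m_0$ and $N:=\log(n')_\ell$. Then
\begin{itemize}
\item[a)] $\sum_{i=m_0}^{m-1}\mu(h+J,i)\geq N-O(\ell L^{-6})$;
\item[b)] $\mu(h+J+1,\ m+\lceil\ell L^{-7}\rceil)\geq n^{-5}$.
\end{itemize}
\end{prop}

\begin{proof}
a) Let $d:=\lceil2\delta\ell\rceil$. For $m_0\leq j\leq m$ we have $\min(j,n-j)\leq2\ell$ and $\mu(h,j)\geq n^{-5}$. Since $(1+\eta)^Jn^{-5}\geq L$, applying Proposition \ref{dich} $J$ times gives
$$\mu(h+J,j-Jd)\geq\log(n-j)-L^{-6}\qquad(m_0+Jd\leq j\leq m).$$
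Sum over $j<m$, and use $Jd=O(\ell L^{-7})$.

\smallskip
b) Suppose that a full orbit $O$ of genus at least $h+J+1$ violates the bound. Let $\kappa$ be a sufficiently large constant multiple of $\ell L^{-6}$. By monotonicity,
\begin{equation}\label{tail}
\sum_{i\geq m_0}\psi_O(i)\leq N+\lceil\ell L^{-7}\rceil L+1\leq N+\kappa .
\end{equation}

Order $[n]$ at random. Let $E_0$ be the tuple of the first $m_0$ points, and $E$ the tuple of the next $\ell$. Put $Z:=(E_0,E,E_0x,E_0xy)$. Observe that $(E_0x,Ex)$ is again uniform and independent of $(x,y)$. The chain rule, together with \eqref{tail}, a) and \eqref{cond}, gives
\begin{gather*}
\HH(x|Z),\ \HH(y|Z),\ \HH(xy|Z)\ \leq\ N+\kappa,\\
\HH(Ex|Z),\ \HH(Exy|Z,x)\ \geq\ N-\kappa .
\end{gather*}

We convert these into pointwise bounds. Write $\sigma(V|Z):=-\log\Pr(V|Z)$, a random variable with mean $\HH(V|Z)$. Let $(V,U,Z')$ be one of the triples
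$$(x,\,Ex,\,Z),\qquad(y,\,Exy,\,(Z,x)),\qquad(xy,\,Exy,\,Z).$$
Given $Z'$, the variable $U$ is a function of $V$ and takes at most $e^N$ values. Hence
$$\EE\,e^{\sigma(U|Z')-N}\leq1,\qquad\EE\,e^{\sigma(U|Z')-\sigma(V|Z)}\leq1 .$$
So the positive parts of both exponents have mean at most $1$, while the exponents themselves have mean at least $-2\kappa$. It follows that $\sigma(U|Z')$ and $\sigma(V|Z)$ are within $O(\kappa)$ of $N$ in $L^1$.

By Markov's inequality we can fix a value of $Z$ for which all six quantities are $N+O(\kappa)$ with conditional probability at least $1/2$. On this event
$$\sigma(x,y|Z)\geq\sigma(Ex|Z)+\sigma(Exy|Z,x)\geq2N-O(\kappa).$$
Let $A,B,C$ be the sets of values taken on this event by $x,y,xy$. Each has at most $e^{N+O(\kappa)}$ elements, and at least $e^{2N-O(\kappa)}$ pairs in $A\times B$ have their product in $C$. Moreover the map $x\mapsto Ex$ has fibres of size $e^{O(\kappa)}$ on $A$: each element has probability at least $e^{-N-O(\kappa)}$, and each fibre has probability at most $e^{-N+O(\kappa)}$.

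Since $Z$ is fixed, we may identify the complements of $E_0$, $E_0x$ and $E_0xy$ with $[n']$, and regard $A,B,C$ as subsets of $\Sn_{n'}$. Theorem \ref{bsg} yields an $e^{O(\kappa)}$-approximate subgroup $H$ and an element $z$ with
$$|H|\leq e^{N+O(\kappa)},\qquad|(Ez)H|\geq e^{N-O(\kappa)} .$$
As $\ell\leq n'/2$ and $\kappa=O(\ell L^{-6})$, this contradicts Proposition \ref{jordan} in degree $n'$.
\end{proof}

\begin{cor}\label{local}
There is an integer $w$, with $2\ell_0\leq w\leq4\ell_0$, which has the following property. Let $x$ be a simple loop in a full orbit of genus at least $3k$, and let $W$ be an independent uniform $w$-subset of $[n]$. Let $x'$ be a conditionally independent copy of $x$, given $W$ and the restriction of $x$ to $[n]\setminus W$. Then $\Pr(x'\neq x)\geq1/4$.
\end{cor}

\begin{proof}
Corollary \ref{basic} c), applied to $(\ell_0+1)$-tuples, gives $\mu(2k,\ell_0)\geq1$. Starting from $m=\ell_0$, apply Proposition \ref{grow} b) repeatedly. After $O(L^8)$ applications we reach an $m$ with $\ell_0\leq\ell=n-m\leq2\ell_0$. The genus has increased only by $O(L^{25})$.

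Put $w:=2\ell$, so that $m_0=n-w$. By part a) of the proposition,
$$\HH(x\mid W,x|_{[n]\setminus W})\geq\log(w!/\ell!)-O(\ell L^{-6})\geq\tfrac13\log w! .$$
Conclude by \eqref{fano}.
\end{proof}

\begin{theo}\label{equi}
Let $G$ be $\Sn_n$ or $\An_n$, with $n$ large, and let $h\geq(\log n)^{99}$. Let $v$ be uniform in the orbit of any surjection $\Pi_h\to G$. Then the value of a simple loop is within $1/n$ of the uniform law on $G$, in total variation.
\end{theo}

\begin{proof}
We first need a character bound. Let $\chi$ be the character of an irreducible representation $V$ of $\Sn_w$ of dimension greater than $1$. We claim that
\begin{equation}\label{char}
\chi(z)/\chi(1)\leq1-1/(16w^2)\qquad(z\neq1).
\end{equation}
The function $D(z):=(2-2\chi(z)/\chi(1))^{1/2}$ is the normalized Hilbert--Schmidt distance of $z$ from $1$, so it is a subadditive class function. The commutator of $z$ with a suitable transposition is a $3$-cycle or a double transposition, and a $3$-cycle is a product of two double transpositions. So $D\leq4D(z)$ on $3$-cycles, and $D\leq4wD(z)$ on $\An_w$. But $\chi$ has mean zero on $\An_w$, so $D\geq\sqrt2$ somewhere on $\An_w$. This proves \eqref{char}.

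Let $s:=\lceil400w^3\log w\rceil$. Since $6sk\leq h$, there are $2s$ disjoint blocks of genus $3k$. Condition on their orbits and on the other handles. Except with probability $2sn^{-100}$ all these orbits are full, and we assume that they are. Let $y_1,x_1,\dots,y_s,x_s$ be the first entries of the blocks. They are independent, and $\gamma:=y_1x_1\cdots y_sx_s$ is the value of a simple loop.

Fix a $w$-subset $W$. Starting from $\gamma_0:=1$, define recursively
$$t_i:=\gamma_{i-1}y_i,\qquad W_i:=Wt_i,\qquad\gamma_i:=t_ix_i^0,\qquad z_i:=t_i\,x_i(x_i^0)^{-1}\,t_i^{-1}.$$
Here $x_i^0$ is a permutation which agrees with $x_i$ outside $W_i$, chosen by a fixed rule from $W_i$ and this restriction. Then $z_i$ lies in $\Sn(W)$, and $\gamma=z_1\cdots z_s\gamma_s$. Given all the $y_i$ and $x_i^0$, the $z_i$ are independent. The law $\nu_i$ of $z_i$ depends only on the data with index at most $i$.

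Condition on the data with index less than $i$, and let $\xi\in V$ be a vector depending on them. Suppose for a moment that the injection $t_i|_W$ is uniform. Then $W_i$ is a uniform subset, and the law of $\nu_i$ is invariant under conjugation by $\Sn(W)$. Let $\hat\nu_i$ be the mean of $z_i$ acting on $V$, and let $z,z'$ be independent samples of $\nu_i$. Schur's lemma, \eqref{char} and Corollary \ref{local} give
$$\EE\|\xi\hat\nu_i\|^2=\|\xi\|^2\ \EE\,\frac{\chi(z'z^{-1})}{\chi(1)}\leq\Big(1-\frac1{64w^2}\Big)\|\xi\|^2 .$$
By Corollary \ref{basic} c), the true law of $t_i|_W$ is at least half the uniform one. Since $\|\xi\hat\nu_i\|\leq\|\xi\|$ always, the true expectation is at most $(1-1/(128w^2))\|\xi\|^2$.

Let $\nu$ be the convolution of the $\nu_i$, and $\bar\nu$ its average under multiplication by $\An(W)$. Plancherel's formula gives
$$\EE\|\nu-\bar\nu\|_1^2\leq w!\,\big(1-1/(128w^2)\big)^s\leq n^{-20}.$$
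So left multiplication by a $3$-cycle in $W$ moves the law of $\gamma$ by at most $2n^{-10}$. As $W$ is arbitrary, multiplication by any element of $\An_n$ moves it by at most $2n^{-9}$.

Now remove the conditioning. The law of a simple loop is within $3n^{-9}$ of an $\An_n$-invariant law, and by Corollary \ref{basic} c) it gives almost equal mass to the cosets of $\An_n$ in $G$.
\end{proof}

\section{Splitting off and cancelling handles}

In this section $G=G_n$ is $\Sn_n$ or $\An_n$. For $m<n$, let $G_m$ be the subgroup fixing all the points greater than $m$. A handle $\{1,y\}$ is called {\bf degenerate}. By \eqref{m2} it commutes with every handle, up to equivalence.

\begin{lemma}\label{degen}
If the vector $u$ generates $G$, then $\{1,y\}u\sim\{1,y'\}u$ for all $y,y'\in G$.
\end{lemma}

\begin{proof}
By \eqref{m3}, $\{1,y\}\{a,b\}\sim\{a,b\}\{1,by\}$. So $y$ can be multiplied on the left by any entry $b_i$ of $u$. Applying the second move of \eqref{m1} beforehand, and undoing it afterwards, the same holds for $a_i^{-1}$.
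\end{proof}

Put $h(n):=3\lceil(\log n)^{99}\rceil$.

\begin{cor}\label{split}
A vector of genus $h\geq h(n)$ which generates $G$ is equivalent to $u\{1,1\}^{h-h(n)}$, where $u$ generates $G$.
\end{cor}

\begin{proof}
Let $h>h(n)$. By Corollary \ref{basic} a) we may assume that three consecutive blocks of genus $h(n)/3$ each generate $G$. By Theorem \ref{equi}, the simple loops of each block take more than $|G|/2$ values. So the product of some simple loop of the first block and some simple loop of the second has value $1$.

Acting on these two blocks we obtain a degenerate handle, while the third block still generates $G$. Apply Lemma \ref{degen}, and repeat.
\end{proof}

By Schur, $H_2(G_m,\ZZ)=\ZZ/2$ for $m\geq8$. Fix a Schur cover $\tilde G$ of $G$, with kernel $\{\pm1\}$. The element $-1$ is the commutator of lifts of $(12)(34)$ and $(13)(24)$ (see \cite{HH}). So the preimage of $G_m$ is a Schur cover of $G_m$ for every $m\geq8$. For a vector $v$ we set
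$$\omega(v):=\prod[\tilde a_i,\tilde b_i]\in\tilde G .$$
This does not depend on the lifts, and it is constant on orbits.

\begin{defin}
We write $v\approx v'$ if $v$ and $v'$ are joined by a chain of equivalences, insertions of degenerate handles and deletions of degenerate handles. The {\bf width} of the chain is the largest genus which occurs in it.
\end{defin}

Such chains preserve $\omega$. If $v\approx v'$ in width $W$ and $u$ generates $G$, then by Lemma \ref{degen} the vectors $uv$ and $uv'$ become equivalent once both are padded with trivial handles to the genus of $u$ plus $W$. The same holds for $vu$ and $v'u$.

Over any group $P$ we have, in bounded width,
\begin{equation}\label{rules}
\begin{gathered}
\{x,x\}\approx\emptyset,\qquad\{x,y\}\{y,x\}\approx\emptyset,\\
\{x,yy'\}\approx\{x,y\}\cdot{}^y\{x,y'\},\qquad\{xx',y\}\approx{}^x\{x',y\}\cdot\{x,y\}.
\end{gathered}
\end{equation}
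The first rule follows from \eqref{m1}. The third is \eqref{m3} with $c=1$. The second is the case $y'=y^{-1}$ of the third, by \eqref{m1}, and the fourth follows from the third by taking inverses.

The first, third and fourth rules are the defining relations of the exterior square $P\wedge P$. Hence {\em two vectors with the same image in $P\wedge P$ are joined by a chain.} By Miller's theorem (\cite{Mi}, \cite{BL}), the kernel of the commutator map $P\wedge P\to P$ is $H_2(P,\ZZ)$. So the image of $v$ in $P\wedge P$ is determined by $\ev(v)$ if $P$ is free, and by $\omega(v)$ if $P=G_m$ with $m\geq8$.

In particular ${}^z\{x,y\}\approx\{z,[x,y]\}\{x,y\}$ over the free group on $x,y,z$. Specializing one such chain, this holds over every group in bounded width. By induction, using \eqref{m2} and \eqref{rules}, we obtain for $v$ of genus $h$
\begin{equation}\label{conj}
{}^zv\approx\{z,\ev(v)\}\,v\qquad\text{in width }O(h).
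\end{equation}

Finally, let $\tau$ be a $3$-cycle, and let $c\in\An_n$ fix its support pointwise. Then, in bounded width,
\begin{equation}\label{torus}
\{\tau,c\}\approx\emptyset\approx\{c,\tau\}.
\end{equation}
Indeed, by Ore's theorem \cite{Or} we have $c=[x,y]$ with $x,y$ even and disjoint from $\tau$. So $\{x,y\}={}^\tau\{x,y\}\approx\{\tau,c\}\{x,y\}$, and we can cancel $\{x,y\}$.

\begin{lemma}\label{descent}
Let $v$ be a vector of genus $h\geq1$ over $G_m$ with $\ev(v)=1$, where $m\geq22h+3$. Then $v$ is joined, in width $O(h)$, to a vector over $G_{m-1}$ of genus at most $3h$.
\end{lemma}

\begin{proof}
Call a handle thin if one of its entries is a $3$-cycle or the identity. Every element of $G_m$ has the form $x'\sigma$, with $x'\in G_{m-1}$ and $\sigma$ a $3$-cycle or the identity. By \eqref{rules},
$$\{x'\sigma,y'\tau\}\approx{}^{x'}\{\sigma,y'\tau\}\cdot\{x',y'\}\cdot{}^{y'}\{x',\tau\}.$$
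Moving the middle handles to the left by \eqref{m2}, we get $v\approx v'u$. Here $v'$ has genus $h$ over $G_{m-1}$, and $u$ consists of $2h$ thin handles over $G_m$.

Consider a thin handle $\{x,\tau\}$. Write $x=x''c$, where $x''\in G_m$ moves at most $8$ points, and $c$ is even and fixes the support of $\tau$ pointwise. By \eqref{rules} and \eqref{torus}, $\{x,\tau\}\approx\{x'',\tau\}$. Handles $\{\tau,x\}$ are treated in the same way. So we may assume that the entries of $u$ move at most $22h$ points in all.

Choose two points $p,q<m$ outside this set, and let $z$ be the $3$-cycle $(m\,p\,q)$. Then ${}^zu$ is a vector over $G_{m-1}$. The even permutation $\ev(u)=\ev(v')^{-1}$ fixes $m$, $p$ and $q$. So ${}^zu\approx u$, by \eqref{conj} and \eqref{torus}.
\end{proof}

\begin{theo}\label{boundary}
Let $n$ be large and $g\geq(\log n)^{100}$. Two vectors of genus $g$ which generate $G$ are equivalent if and only if they have the same invariant $\omega$.
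\end{theo}

\begin{proof}
We claim that a vector $v$ of genus at most $2h(n)$ with $\omega(v)=1$ satisfies $v\approx\emptyset$ in width $O(h(n))$.

Fix an absolute constant $m_*\geq8$ such that, for all $m\geq m_*$, Corollary \ref{split} holds in degree $m$ and $m\geq22h(m)+3$. Any vector over such a $G_m$ can be {\em compressed} to genus at most $h(m)$: insert two degenerate handles which generate $G_m$, apply Corollary \ref{split}, and delete the trivial handles. This raises the genus along the way by at most $2$.

We alternately compress and apply Lemma \ref{descent}, for $m=n,n-1,\dots$. The width stays $O(h(n))$ throughout, and we arrive at a vector over $G_{m_*}$ of genus at most $h(m_*)$ with $\omega=1$. There are only finitely many such vectors, and each of them is joined to $\emptyset$. The claim follows.

By Corollary \ref{split}, the two given vectors are equivalent to $u_1$ and $u_2$ padded with trivial handles, where $u_1,u_2$ have genus $h(n)$ and generate $G$. Let $\bar u_1$ be obtained from $u_1$ by reversing the order of all its entries. Then $\omega(\bar u_1u_2)=\omega(u_1\bar u_1)=1$, so the claim applies to both products. After padding to genus $g$ we get $u_1\sim u_1(\bar u_1u_2)=(u_1\bar u_1)u_2\sim u_2$.
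\end{proof}

\section{The irreducible components of the space of covers}

Let $C_1,\dots,C_r$, where $r\geq0$, be nontrivial conjugacy classes of $G$. Let $\mathcal H(G,g;C_1,\dots,C_r)$ be the space of connected $G$-covers of smooth complex curves of genus $g$, with $r$ ordered branch points whose local monodromies lie in the given classes. For $G=\Sn_n$ it is the Hurwitz space of degree $n$ covers with full monodromy group and prescribed ramification profiles.

This space is a finite \'etale cover of the stack $\mathfrak M_{g,r}$. By Riemann's existence theorem its irreducible components correspond to orbits of {\bf Hurwitz vectors} $(v;c_1,\dots,c_r)$. Here $v$ has genus $g$, $c_j\in C_j$, $\ev(v)c_1\cdots c_r=1$, and the entries generate $G$. The orbits are taken for simultaneous conjugation and for the pure mapping class group. The latter acts through those automorphisms of the free group on the entries which fix the word $\ev(v)c_1\cdots c_r$ and the conjugacy class of each $c_j$.

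\begin{defin}
A class of $G$ is {\bf split} if its preimage in $\tilde G$ consists of two conjugacy classes. If all the $C_j$ are split, choose one class $\tilde C_j$ over each $C_j$. Let $\tilde c_j\in\tilde C_j$ lift $c_j$, and set
$$\varepsilon:=\omega(v)\,\tilde c_1\cdots\tilde c_r\in\{\pm1\}.$$
\end{defin}

The sign $\varepsilon$ is constant on orbits, because the whole Hurwitz vector lifts to $\tilde G$. By Schur's criterion (\cite[Chapter 3]{HH}), a class is split exactly in two cases, fixed points being counted as cycles:
\begin{enumerate}
\item all its cycle lengths are odd;
\item its cycle lengths are pairwise distinct, and either $G=\An_n$ or the class is odd.
\end{enumerate}

\begin{theo}\label{main}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, let $G$ be $\Sn_n$ or $\An_n$, and let $g\geq(\log n)^{100}$. Let $C_1,\dots,C_r$ be nontrivial classes of $G$, an even number of which are odd. Then $\mathcal H(G,g;C_1,\dots,C_r)$ is nonempty, and:
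\begin{enumerate}
\item if some $C_j$ is not split, it is irreducible;
\item if all the $C_j$ are split, in particular if $r=0$, it has exactly two irreducible components, which are distinguished by $\varepsilon$.
\end{enumerate}
\end{theo}

\begin{proof}
Fix elements $c_j^0\in C_j$. Their product is even, so its inverse is a commutator in $\An_n$. Take one handle realizing this commutator, two degenerate handles which generate $G$, and one handle with $\omega=\pm1$, and pad with trivial handles. This shows that the space is nonempty, and that in case (2) both values of $\varepsilon$ occur.

The entries $c_j$ can be moved past handles and past each other as in \eqref{m2}. We shall also use the identity
\begin{equation}\label{push}
[a,b]\,c=(aca^{-1})\,[a,c^{-1}b],
\end{equation}
whose substitution is an automorphism of the free group on $a,b,c$.

\smallskip
{\bf Step 1: we may assume that $v$ generates $G$.}
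Bring the $c_j$ with $j$ in a set $I$ next to the last handle, and apply \eqref{push} to their product $c_I$. This shows that $b_g^{-1}c_I$ is the value of a simple loop.

Now repeat the proof of Lemma \ref{gen} for the orbit of a Hurwitz vector, using the $b_g^{-1}c_I$ as a third family of subproducts. The bounds $1/4$ and $7/8$ become $1/6$ and $11/12$. As in Corollary \ref{basic} a), the handles generate $G$ with positive probability.

\smallskip
{\bf Step 2: we may assume that $c_j=c_j^0$ for all $j$.}
Let $z\in G$. By Corollary \ref{split}, Lemma \ref{degen} and \eqref{m1}, we may assume that $v=u\{z,1\}$, where $u$ generates $G$. Move the last handle in front of $c_j$, and apply \eqref{push}. Then move the new handle back, conjugating only the handle.

This replaces $c_j$ by $zc_jz^{-1}$, and $\{z,1\}$ by a conjugate of $\{z,c_j^{-1}\}$. It changes neither $u$ nor the other $c_i$. We can therefore normalize the $c_j$ one after the other.

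\smallskip
{\bf Step 3.}
Now $\ev(v)$ is fixed, so $\omega(v)$ has two possible values. By Theorem \ref{boundary} there are at most two orbits. This proves (2).

If $C_j$ is not split, there is a $z$ centralizing $c_j^0$ whose lift anticommutes with a lift of $c_j^0$. For this $z$ the move of Step 2 preserves all the $c_i^0$ and changes the sign of $\omega(v)$. This proves (1).
\end{proof}

\begin{rem}\label{fixed}
For a fixed finite group $Q$ and $g\gg0$, Lemmas \ref{gen} and \ref{mix} with $X=Q$ take the place of Corollary \ref{basic} and Theorem \ref{equi}, and Lemma \ref{descent} is not needed. The arguments above then give the theorem of \cite{CLP2}. In particular, if $H_2(Q,\ZZ)=0$, the Hurwitz vectors with given classes form at most one orbit of the mapping class group.
\end{rem}

We end by showing that a power of $\log n$ is necessary. The construction adapts the argument by which Dunfield and Thurston \cite{DT} obtain alternating quotients of mapping class groups. It gives an analogue of the characteristic quotients of \cite{FL}.

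\begin{prop}\label{sharp}
For every large $g$ there is an $n$, with $g\leq\log n\leq18g$, such that the space of unramified $\An_n$-covers of curves of genus $g$ has at least three components.
\end{prop}

\begin{proof}
Let $Q$ be the Mathieu group $M_{11}$. It is simple of order $7920$, and has trivial multiplier and no outer automorphisms. Let $Y$ be the set of Hurwitz vectors $(v;c)$ for $Q$, with $c$ in a fixed nontrivial class, modulo conjugation. Put $n:=|Y|$. Then $|Q|^{g-O(1)}\leq n\leq|Q|^{2g}$, which gives the stated bounds.

Six distinct elements of $Y$ define a Hurwitz vector for $Q^6$, by Hall's lemma on subdirect products of simple groups. Since $H_2(Q^6,\ZZ)=0$, Remark \ref{fixed} shows that the mapping class group $\Gamma$ of a closed genus $g$ surface with one marked point is $6$-transitive on $Y$. So its image contains $\An_n$.

The point pushing subgroup $\pi\lhd\Gamma$ is the fundamental group of the closed surface. The move \eqref{push} on the last handle is trivial modulo $c$, so it belongs to $\pi$. It acts nontrivially on a vector whose last handle is $\{1,1\}$. Hence the image of $\pi$, being normal in that of $\Gamma$, contains $\An_n$.

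The nonseparating simple loops generate $\pi$, and they are all conjugate in $\Gamma$. So none of them acts trivially on $Y$, and all have the same sign. This sign is $+1$, since one of them is a product of two others. We obtain a surjection $\pi\to\An_n$ which kills no nonseparating simple loop. On the other hand, both values of $\varepsilon$ are taken by surjections with a trivial handle.
\end{proof}

\section{Some open questions}

We have made no effort to lower the exponent $100$, most of which comes from the last step in the proof of Theorem \ref{equi}. Proposition \ref{sharp} suggests asking whether $g\geq C\log n$ is already sufficient.

It is also natural to ask for the analogue of Theorem \ref{main} for a finite classical group, with a genus bound which is polylogarithmic in the rank. Lemmas \ref{gen} and \ref{mix} hold for every finite group. What is missing is a linear counterpart of Propositions \ref{jordan} and \ref{dich}.

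Finally, the method says nothing about the remaining components in genus $O(\log n)$. One would like to know whether they all come from actions of mapping class groups, as the one in Proposition \ref{sharp} does.

\end{document}
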